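# The sharp lifespan at the Strauss exponent on Kerr black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $-\Box_g u=|u|^p$ outside a Kerr black hole, for all $|a|<M$. For $1<p\le1+\sqrt2$, every nonzero smooth compactly supported profile, multiplied by a sufficiently small $\varepsilon>0$, leads to blow-up. No sign condition is needed. At $p=1+\sqrt2$ the lifespan satisfies $\log T_\varepsilon\simeq\varepsilon^{-p(p-1)}$, unless the black hole absorbs the linear wave in finite time, in which case $\log T_\varepsilon\simeq\varepsilon^{-p^2(p-1)}$. The lower bound is new even on Schwarzschild, where it answers a question of Lai and Zhou.

## 1. Introduction

### The problem

By scaling we take $M=1$ and $|a|<1$. Put
$$\Delta=r^2-2r+a^2=(r-r_+)(r-r_-),\qquad A=r^2+a^2,\qquad \rho^2=r^2+a^2\cos^2\theta .$$
In Boyer–Lindquist coordinates the volume form is $\rho^2\,dt\,dr\,d\omega$, and
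$$\rho^2\Box=\partial_r\Delta\partial_r-\Delta^{-1}(A\partial_t+a\partial_\phi)^2+a^2\sin^2\theta\,\partial_t^2+2a\,\partial_t\partial_\phi+\Delta_{\mathbb S^2}.\tag{1.1}$$

Fix a compactly supported cutoff $0\le\chi(r)\le1$ equal to $1$ near $r_+$. Let $t^*=t+\bar t(r)$ and $\phi^*=\phi+\bar\phi(r)$, where $\bar t'=\chi(A/\Delta-1)$, $\bar\phi'=\chi a/\Delta$, and $\bar t,\bar\phi$ vanish for large $r$. These coordinates are regular at the future event horizon. The slices $\Sigma_s=\{t^*=s,\ r\ge r_+\}$ are spacelike, with future unit normal $n$. We consider
$$-\Box u=|u|^p,\qquad (u,nu)|_{\Sigma_0}=\varepsilon(u_0,u_1),\tag{1.2}$$
with real $u_0,u_1\in C_c^\infty(\Sigma_0)$. The support may meet the horizon.

For $1<p\le3$, the energy inequality and $H^1\subset L^{2p}$ give the standard local theory. Data in $H^1\times L^2$ have a unique maximal solution in $CH^1\cap C^1L^2$, supported in the causal future of the data. For data of small norm $\delta$, it exists on any fixed time interval and differs there from the linear solution by $O(\delta^p)$. Let $T_\varepsilon$ be the maximal $t^*$-time of existence for (1.2).

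Write $p_c=1+\sqrt2$, $\gamma=1+2p-p^2$, $p'=p/(p-1)$, and
$$\mathcal T(C,\delta)=\begin{cases}C\delta^{-p(p-1)/\gamma},&1<p<p_c,\\ \exp\big(C\delta^{-p(p-1)}\big),&p=p_c.\end{cases}$$
At $p=p_c$ we have $\gamma=0$ and $p(p-1)=2+\sqrt2$.

### Previous results

On Minkowski space $p_c$ is the critical power (John [7], Schaeffer [16]), and the lifespan has the form $\mathcal T(C,\varepsilon)$ (Lindblad [11], Zhou [20]). On black holes the following is known.

* **Global existence** for $p>p_c$ was proved by Lindblad, Metcalfe, Sogge, Tohaneanu and Wang [12] for small $|a|$. Metcalfe and Wang [15] extended it to asymptotically flat backgrounds with a local energy estimate.
* **Lower bounds.** Wang [18] and Dai, Fang and Wang [4] proved the expected subcritical bound for $2<p<p_c$. Wang also treats $p=2$. At $p=p_c$ their bound is $\exp(c\varepsilon^{-2\sqrt2})$.
* **Blow-up for $a=0$.** After [2, 10], Lai and Zhou [9] obtained the upper bound $\mathcal T(C,\varepsilon)$ for $2\le p\le p_c$ and nonnegative data supported away from the horizon. They state that the optimality of their critical bound $\exp(C\varepsilon^{-2-\sqrt2})$ remains to be proved.
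* **Blow-up for $a\ne0$.** Liu and Wang [13] proved blow-up for $p<p_c$, for a special family of data located far from the black hole, whose shape depends on $\varepsilon$. Their result covers neither $p=p_c$ nor fixed profiles.

### The result

Let $u_L$ solve $\Box u_L=0$ with data $(u_0,u_1)$. Call the data **absorbed** if $u_L=0$ on $\{t^*\ge t_1,\ r\ge r_+\}$ for some $t_1$.

**Theorem.** *Let $|a|<M$ and $(u_0,u_1)\neq(0,0)$. Put $\delta=\varepsilon^p$ if the data are absorbed, and $\delta=\varepsilon$ otherwise. There are $c,C,\varepsilon_0>0$ such that for $0<\varepsilon<\varepsilon_0$:*

*(a) $T_\varepsilon\le\mathcal T(C,\delta)$ if $1<p\le p_c$;*

*(b) $T_\varepsilon\ge\mathcal T(c,\delta)$ if $2<p\le p_c$.*

*In particular, for $p=1+\sqrt2$ and data that are not absorbed,*
$$\exp\big(c\varepsilon^{-2-\sqrt2}\big)\le T_\varepsilon\le\exp\big(C\varepsilon^{-2-\sqrt2}\big).$$

Absorbed data are exceptional. By Lemma 3 they form a closed proper linear subspace, and nonzero nonnegative data supported where $t^*=t$ are never absorbed. They do exist: solve backwards from zero data on $\Sigma_1$ and nonzero data on the horizon supported in $\frac13<t^*<\frac23$.

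The new statements are:

* the sharp critical lower bound, for every $|a|<M$ including $a=0$;
* critical blow-up, and subcritical blow-up for fixed profiles, when $a\ne0$;
* the removal of sign conditions, with the resulting dichotomy.

For $p<p_c$, the lower bound with $\delta=\varepsilon$ is that of [18, 4]. We claim no lower bound for $p\le2$.

### Method

Part (a) uses the key idea of Lai, Liu, Wakasa and Wang [8], who treated two-dimensional exterior domains. One tests against positive solutions $e^{-\lambda t}\phi_\lambda$ adapted to the boundary, with bounds uniform as $\lambda\to0$. One fixed frequency gives a first lower bound for the nonlinear term, and the low frequencies amplify it. This method builds on [19, 17, 6], and was used on Schwarzschild in [9], together with a cutoff in retarded time.

Here the boundary condition becomes regularity at the *past* horizon. We cut off with a harmonic function that is also regular there, and we combine the frequencies by an $L^p$ inequality for the Laplace transform.

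Part (b) follows the scheme of [12]. Its new ingredient is Proposition 4, in which the dyadic pieces of the source are summed in $\ell^p$. This loses only $(\log T)^{1/p}$.

## 2. Outgoing coordinates and modes

Let $dr_*=(A/\Delta)dr$, $U=t-r_*+c_0$ and $\varphi=\phi-\int a\Delta^{-1}dr$. In the coordinates $(U,r,\theta,\varphi)$ the volume form is $\rho^2dU\,dr\,d\omega$, and
$$\rho^2\Box=\partial_r\Delta\partial_r-2(A\partial_U+a\partial_\varphi)\partial_r-2r\partial_U+a^2\sin^2\theta\,\partial_U^2+2a\,\partial_U\partial_\varphi+\Delta_{\mathbb S^2}.\tag{2.1}$$
In Sections 2 and 3, partial derivatives refer to these coordinates. Define
$$\tau=U+k(r),\qquad k(r_+)=r_+,\qquad k'=\frac{r^2-r_+^2}{\Delta}=\frac{r+r_+}{r-r_-}.$$
Then $r\le k\lesssim r$, and (2.1) gives
$$\Box\tau=0,\qquad \rho^2\nabla\tau=-A(r_+)\partial_r+(a^2\sin^2\theta-Ak')\partial_U+a(1-k')\partial_\varphi .\tag{2.2}$$
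In particular $\nabla\tau$ has bounded coefficients.

Fix $R$, and consider data supported in $r\le R$. The function $\tilde U=t-\int\Delta^{-1}\sqrt{A^2-a^2\Delta}\,dr$ satisfies
$$\rho^2g^{-1}(d\tilde U,d\tilde U)=-a^2\cos^2\theta\le0,\qquad g^{-1}(d\tilde U,dt)<0 .$$
So it is nondecreasing along future causal curves. The difference $\tilde U-U$ is bounded, since its $r$-derivative is $O(r^{-2})$. Also, $U$ is bounded below on $\Sigma_0\cap\{r\le R\}$. Finally, $\tau-t^*$ is a function of $r$ that is bounded below and tends to $+\infty$ as $r\to r_+$.

We may therefore choose $c_0$ so that $\tau\ge t^*$ and the solution is supported, in $r>r_+$, in
$$\Omega=\{t^*\ge0,\ r>r_+,\ U\ge1\}.$$
Each set $\Omega\cap\{\tau\le T\}$ is a compact subset of the open exterior $\{r>r_+\}$. On it, $U,r,t^*\le T$.

**Modes.** Let $\lambda>0$ and $m\in\mathbb Z$. Let $S(\theta)e^{im\varphi}$ be an eigenfunction of $\Delta_{\mathbb S^2}+a^2\lambda^2\sin^2\theta$, with eigenvalue $\mu\le a^2\lambda^2$. The function
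$$\psi=e^{-\lambda U}w(r)S(\theta)e^{im\varphi}$$
solves $\Box\psi=0$ if
$$(\Delta w')'+2(\lambda A-iam)w'+(2\lambda r-2iam\lambda+\mu)w=0.\tag{2.3}$$
At the regular singular point $r_+$, one exponent is $0$ and the other has negative real part. Hence there is a unique solution analytic at $r_+$ with $w(r_+)=1$. We call the resulting $\psi$ a *mode*.

In Boyer–Lindquist coordinates $\psi=e^{-\lambda t}e^{im\phi}S(\theta)\Phi(r)$, where $|\Phi|$ is a constant multiple of $e^{\lambda r_*}|w|$ and
$$(\Delta\Phi')'=Q\Phi,\qquad Q=\Delta^{-1}(\lambda A-iam)^2+2iam\lambda-\mu .\tag{2.4}$$

**Lemma 1.**

*(i) If $\lambda>|m|$, then $|\Phi|$ is positive and nondecreasing on $(r_+,\infty)$.*

*(ii) Every mode satisfies $|w|+|w'|\le C_\psi/r$.*

*(iii) For $0<\lambda\le1$ there is a positive mode $\psi_\lambda$ with $m=0$ such that, uniformly in $\lambda$,*
$$\psi_\lambda+\lambda^{-1}|\partial_r\psi_\lambda|\lesssim\frac{e^{-\lambda U}}{1+\lambda r},\qquad\text{and}\qquad\psi_\lambda\gtrsim1\ \text{ on }\Omega\cap\{\tau\le1/\lambda\}.$$

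*Proof.* (i) Since $A^2-a^2\Delta\ge Ar^2>a^2$, we have $\operatorname{Re}Q>0$. Thus
$$\tfrac12\big(\Delta(|\Phi|^2)'\big)'=\Delta|\Phi'|^2+\operatorname{Re}Q\,|\Phi|^2\ge0 .$$
Moreover $\Delta(|\Phi|^2)'\to0$ as $r\to r_+$, and $\Phi\ne0$ near $r_+$. This proves (i).

(ii) Let $W=\sqrt A\,w\exp(-im\int a\Delta^{-1}dr)$, and let a dot denote $d/dr_*$. Equation (2.4) becomes
$$\ddot W+2\lambda\dot W=VW,\qquad V=\frac{\Delta Q}{A^2}-\lambda^2+A^{-1/2}\frac{d^2}{dr_*^2}A^{1/2}=O(r^{-2}).$$
Put $E=\lambda|W|+|\dot W|$. Variation of constants gives $E(r)\lesssim E(r_1)+\lambda^{-1}\int_{r_1}^r|V|E\,dr$ for $r\ge r_1\ge3$. By Gronwall's inequality,
$$E(r)\lesssim E(r_1)\,e^{C/(\lambda r_1)}.\tag{2.5}$$
This proves (ii). The constants in (2.5) are uniform for $m=0$ and $|\mu|\le1$.

(iii) Take the positive principal eigenfunction $S$, normalized by $\max S=1$. It is axisymmetric, $0\le\mu\le a^2\lambda^2$, and Harnack's inequality gives $S\gtrsim1$. By (i), $w>0$ and $-w'\le\lambda Aw/\Delta$.

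The function $z=-\Delta w'$ vanishes at $r_+$ and satisfies
$$z'+2\lambda A\Delta^{-1}z=(2\lambda r+\mu)w>0 .$$
Hence $z\ge0$, so $w\le1$ and $z'\le3\lambda r$. Integration gives $0\le-w'\lesssim\lambda$. Thus $w\ge\frac12$ on a fixed neighbourhood of $r_+$, and outside that neighbourhood $A/\Delta$ is bounded. It follows that $0\le-w'\le C\lambda w$ everywhere, and so $w\ge e^{-C\lambda r}$.

At $r_1=3/\lambda$ we have $E(r_1)\lesssim1$. So (2.5) gives $w\lesssim1/(\lambda r)$ for $r\ge r_1$. These bounds prove (iii). ∎

**Cutoffs.** Choose a smooth $\eta$ with $0\le\eta\le1$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$, with $|\eta''|\lesssim\eta^{1/p}$. A high power of a standard cutoff will do. For $T\ge1$ put $\eta_T=\eta(\tau/T)$. If $\Box\psi=0$, then (2.2) gives
$$\Box(\eta_T\psi)=2T^{-1}\eta'\,g^{-1}(d\tau,d\psi)+T^{-2}\eta''\,g^{-1}(d\tau,d\tau)\,\psi .$$
The right side is supported where $\tau\simeq T$. On $\Omega$ we have $e^{-\lambda U/2}(1+\lambda r)^{-1}\lesssim(\lambda\tau)^{-1}$. Lemma 1 therefore gives, on $\Omega$,
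$$|\Box(\eta_T\psi_\lambda)|\lesssim T^{-2}e^{-\lambda U/2}\quad(T^{-1}\le\lambda\le1),\qquad|\Box\eta_T|\lesssim T^{-2}\eta_T^{1/p}.\tag{2.6}$$
For each fixed mode $\psi$ it gives
$$|\Box(\eta_T\psi)|\le C_\psi T^{-2}e^{-\lambda U/2},\qquad|\psi|\le C_\psi/\tau .\tag{2.7}$$

**The data term.** For a solution $u$, define
$$D[\Psi]=\int_{\Sigma_0}(\Psi\,nu-u\,n\Psi)\,d\sigma .$$
Suppose that the data have $H^1\times L^2$ norm at most $\delta$. On $\Sigma_0\cap\{r\le R\}$ we have $|dU/dr|\simeq1/\Delta$, and
$$n=O(1)\partial_r+O(\Delta^{-1})\partial_U+O(\Delta^{-1})\partial_\varphi .$$
By the trace theorem, $\|u\|_{L^2(\mathbb S^2)}\lesssim\delta$ on every sphere in $\Sigma_0$. Hence
$$|D[\Psi]|\lesssim\delta\sup\big(|\Psi|+|\partial_r\Psi|\big)+\delta\int\sup_{\mathbb S^2}\big(|\partial_U\Psi|+|\partial_\varphi\Psi|\big)\,dU,$$
where the supremum and the integral are taken along $\Sigma_0\cap\{r\le R\}$. Consequently, uniformly in $T\ge1$ and $0<\lambda\le1$,
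$$|D[\eta_T]|+|D[\eta_T\psi_\lambda]|\lesssim\delta .\tag{2.8}$$
For a fixed mode, $D[\psi]$ converges absolutely and
$$|D[\psi]-D[\eta_T\psi]|\le C_\psi\,\delta\,e^{-\lambda T/2}.\tag{2.9}$$

## 3. Blow-up

**Proposition 2.** *Let $1<p\le p_c$. Fix $R$, a mode $\psi$ and $\kappa>0$. Suppose that the data are supported in $r\le R$, have $H^1\times L^2$ norm at most $\delta$, and satisfy $|D[\psi]|\ge\kappa\delta$. If $\delta$ is small, the lifespan $T_*$ of the solution of $-\Box u=|u|^p$ is at most $\mathcal T(C,\delta)$.*

*Proof.* Let $T<T_*$, and let $\Psi$ be smooth on $r>r_+$ and vanish for $\tau\ge T$. Since $\Omega\cap\{\tau\le T\}$ is compact, Green's formula gives
$$D[\Psi]+\int_\Omega|u|^p\Psi=-\int_\Omega u\,\Box\Psi .\tag{3.1}$$
Define
$$G(T)=\int_{\Omega\cap\{\tau\le T\}}|u|^p,\qquad H(T)=T^{p-3}G(T),$$
$$f_T(U)=T^{-2}\int|u|\,\mathbf 1_{\Omega\cap\{\tau\le T\}}\,\rho^2dr\,d\omega .$$
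Since $r\le T$ in the last integral, Hölder's inequality gives $\|f_T\|_{L^p(0,\infty)}^p\lesssim H(T)$.

*Step 1: low frequencies.* For $1\le s\le T/2$, take $\Psi=\eta_T\psi_{1/s}$. Lemma 1(iii), (2.6) and (2.8) give
$$G(s)\le C_1\delta+C\int_0^\infty f_T(U)e^{-U/(2s)}\,dU .$$
By Hölder's inequality,
$$G(s)\lesssim\delta+s^{1/p'}H(T)^{1/p}.\tag{3.2}$$
Substituting $U=sy$ gives
$$s^{-1}(G(s)-C_1\delta)_+\lesssim\int_0^\infty f_T(sy)e^{-y/2}dy .$$
Take the $L^p(ds)$ norm. By Minkowski's inequality and $\int_0^\infty y^{-1/p}e^{-y/2}dy<\infty$,
$$\int_1^{T/2}(G(s)-C_1\delta)_+^p\,s^{-p}\,ds\lesssim H(T).\tag{3.3}$$

*Step 2: one fixed frequency.* We claim that there is $T_0$, independent of $\delta$, such that
$$H(T)\gtrsim\delta^p\qquad\text{for }T_0\le T<T_*.\tag{3.4}$$
We may assume $H(T)\le\delta^p$. Then (3.2) gives $G(s)\lesssim\delta s^{1/p'}$ for $1\le s\le T/2$.

Let $s_0\ge1$ be fixed and $T\ge2s_0$. Since $t^*\le\tau$, the local theory gives $G(s_0)\le C(s_0)\delta^p$. Using $|\psi|\lesssim1/\tau$ and integrating by parts in $\tau$,
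$$\int_{\Omega\cap\{\tau\le T/2\}}|u|^p|\psi|\lesssim G(s_0)+\frac{G(T/2)}T+\int_{s_0}^{T/2}\frac{G(s)}{s^2}ds\le C(s_0)\delta^p+C\delta s_0^{-1/p}.$$
Now apply (3.1) with $\Psi=\eta_{T/2}\psi$. By (2.7) and (2.9),
$$\kappa\delta\le C\delta e^{-\lambda T/4}+C(s_0)\delta^p+C\delta s_0^{-1/p}+CH(T)^{1/p}.$$
Choose $s_0$ large, then $T_0$ large, then $\delta$ small. This proves (3.4).

*Step 3: an upper bound for $H$.* Take $\Psi=\eta_T$ and put $I=\int|u|^p\eta_T$. The volume of $\Omega\cap\{\tau\le T\}$ is $O(T^4)$. So (2.6) and (2.8) give $I\lesssim\delta+T^{4/p'-2}I^{1/p}$. Hence
$$G(s)\le C_2\delta+Cs^{4-2p'}\qquad(1\le s<T_*/2).$$
Put $s_1=K\delta^{-(p-1)/(3-p)}$, with $K$ large. By (3.4), $G(s)\ge2(C_1+C_2)\delta$ for $s_1\le s<T_*$. Since $p+1-2p'=-\gamma/(p-1)$, we obtain
$$\delta^p\lesssim H(s)\lesssim s^{-\gamma/(p-1)}\qquad(s_1\le s<T_*/2).\tag{3.5}$$

If $\gamma>0$, this gives $T_*\lesssim s_1+\delta^{-p(p-1)/\gamma}$. The second term dominates because $\gamma<p(3-p)$. This proves the subcritical case.

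*Step 4: the critical case.* Let $\gamma=0$, so that $G(s)^ps^{-p}=H(s)^p/s$. Let $J$ be any nonnegative integer with $2^{J+1}s_1<T_*$, and put $H_j=H(2^js_1)$ for $0\le j\le J$. Since $G$ is nondecreasing, $H\gtrsim H_i$ on $[2^is_1,2^{i+1}s_1]$. So (3.3) and (3.5) give
$$C\ge H_j\ge y_j:=c\,\delta^p+c\sum_{0\le i\le j-2}H_i^p .$$
Thus $y_{j+2}\ge y_j(1+cy_j^{p-1})$. As $y_j\le C$, it follows that
$$y_j^{1-p}-y_{j+2}^{1-p}\ge y_j^{1-p}\big(1-(1+cy_j^{p-1})^{1-p}\big)\ge c'>0 .$$
Summing over even $j\le J-2$ gives $J\lesssim1+y_0^{1-p}\lesssim\delta^{-p(p-1)}$. Since $\log s_1\lesssim\log(1/\delta)$, we conclude that $\log T_*\lesssim\delta^{-p(p-1)}$. ∎

## 4. Absorbed data, and the proof of (a)

Let $D_s$ denote the pairing $D$ taken on $\Sigma_s$. Suppose that $u$ is an energy solution of $-\Box u=F\in L^1L^2$ on $0\le t^*\le s$, with bounded support. Apply Green's formula with $\eta_T\psi$ and let $T\to\infty$. By (2.7) and (2.9), every mode satisfies
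$$D_s[\psi]=D_0[\psi]+\int_{0<t^*<s}F\psi .\tag{4.1}$$

**Lemma 3.** *Smooth compactly supported data are absorbed if and only if $D[\psi]=0$ for every mode $\psi$.*

*Proof.* Necessity follows from (4.1). For sufficiency, assume that all the pairings vanish. Take $R$ so large that the data, $\bar t$ and $\bar\phi$ vanish for $r\ge R$. By the boundedness theorem of [3], recalled in (5.1) below, $u_L$ and its first derivatives are bounded, and $\|u_L\|_{L^2(\Sigma_s)}\lesssim1+s$.

*Vanishing for $r\ge R$.* Given a mode, put
$$z(r)=\int_0^\infty\!\!\int_{\mathbb S^2}u_L\,e^{-\lambda t}e^{im\phi}S(\theta)\,d\omega\,dt,\qquad r>R .$$
Then $z\in L^2(r^2dr)$. Integrating (1.1) by parts shows that $z$ solves (2.4).

Apply Green's formula to $u_L$ and $\psi$ in the part of $\{t^*>0\}$ between the radii $r_0>r_+$ and $r>R$. Near $r_+$, the vector field $\nabla r$ has bounded coefficients both in the starred and in the outgoing coordinates. So the flux through the inner cylinder is $O(\int_0^\infty e^{-\lambda U}dt^*)$, which tends to $0$ as $r_0\to r_+$. We get
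$$\Delta(z'\Phi-z\Phi')=\pm D[\psi]=0 .$$
Thus $z$ is a multiple of $\Phi$. If $\lambda>|m|$, Lemma 1(i) and $z\in L^2$ force $z=0$.

For fixed $\lambda$ and $m$, the eigenfunctions $S$ are complete. So the Laplace transform in $t$ of each azimuthal Fourier coefficient of $u_L$ vanishes for all large $\lambda$. Hence $u_L=0$ for $t\ge0$, $r\ge R$.

*Continuation to the horizon.* Let $\xi(r)=r_*-1/r+\text{const}$, with $\xi(R)=0$. Then $\xi'>A/\Delta$, and $|\xi-\bar t|\le b$ on $(r_+,R]$ for some constant $b$. By (1.1), every hypersurface $\xi=h(t)$ with $|h'|\le1$ is noncharacteristic. For $t_c$ large, consider
$$K_\sigma=\Big\{\sqrt{1+(t-t_c)^2}-\sigma\le\xi\le0\Big\}.$$
These compact sets increase with $\sigma$ and are empty for $\sigma<1$. They lie in $\{t^*\ge1\}$ for $\sigma\le t_c-b-1$.

Suppose that one of these sets meets the support of $u_L$, and take the least such $\sigma$. At a point of contact, $u_L$ vanishes on one side of a noncharacteristic hypersurface. The metric is analytic, so this contradicts Holmgren's theorem [5, Theorem 8.6.5].

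Now take $\sigma=t_c-b-1$ and let $t_c\to\infty$. We obtain $u_L=0$ where $r\le R$ and $t+\xi>b+1$. Hence $u_L=0$ for $t^*>2b+1$. ∎

**Proof of Theorem (a).** If the data are not absorbed, Lemma 3 supplies a mode with $|D[\psi]|\gtrsim\varepsilon$. Proposition 2 applies with $\delta\simeq\varepsilon$.

Suppose that they are absorbed by time $t_1$. By the local theory, the data of $u$ on $\Sigma_{t_1}$ have norm $O(\varepsilon^p)$ and are supported in a fixed bounded set. Since $u/\varepsilon\to u_L\not\equiv0$, (4.1) and Lemma 3 give
$$D_{t_1}[\psi_1]=\int_{0<t^*<t_1}|u|^p\psi_1\gtrsim\varepsilon^p .$$
Time translation multiplies a mode by a constant. So Proposition 2 applies from $\Sigma_{t_1}$ with $\delta\simeq\varepsilon^p$. ∎

## 5. The lower bound

In this section we write $t$ for $t^*$ and use the Cartesian coordinates $x$ associated with $(r,\theta,\phi^*)$. Let $\nabla=\nabla_x$ and $\partial=(\partial_t,\nabla)$. Let $Y$ range over the fields $\partial_{x_i}$ and $x_i\partial_{x_j}-x_j\partial_{x_i}$, and let $Y^{\le2}$ denote all products of at most two of them. Time norms are taken over $[0,T]$, and constants are independent of $T$.

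### 5.1. Two known estimates

**Local energy decay on Kerr.** There is $R_0$ such that for each $R\ge R_0$, solutions of $-\Box u=F$ satisfy
$$\begin{aligned}&\|\partial\nabla^{\le2}u\|_{L^\infty L^2}+\|\nabla^{\le2}u\|_{L^2L^2(r\le2R)}+\|\partial\nabla^{\le2}u\|_{L^2L^2(R_0\le r\le2R)}\\&\qquad\le C_R\big(\|(u,nu)(0)\|_{H^3\times H^2}+\|F\|_{L^1H^2}\big).\end{aligned}\tag{5.1}$$
For $F=0$ and all $|a|<M$, this is contained in Dafermos, Rodnianski and Shlapentokh-Rothman [3, Theorems 3.1 and 3.2]. The choice of $\bar t$ is immaterial, by finite-time energy estimates. Duhamel's formula and Minkowski's inequality give the general case.

**Small perturbations of Minkowski space.** Let $\Gamma_0=\{r<2\}$ and $\Gamma_j=\{2^j\le r<2^{j+1}\}$ for $j\ge1$. Put
$$\|v\|_{\ell^s_q}=\big\|2^{js}\|v\|_{L^2L^2(\Gamma_j)}\big\|_{\ell^q(j\ge0)},$$
$$\|v\|_{LE}=\|\partial v\|_{L^\infty L^2}+\|\partial v\|_{\ell_\infty^{-1/2}}+\|v\|_{\ell_\infty^{-3/2}}.$$
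On $\mathbb R^{1+3}$, let $\tilde P=\partial_t^2-\Delta_x-\partial_\alpha\tilde h^{\alpha\beta}\partial_\beta$, with $\tilde h$ smooth and symmetric. Assume that $\langle x\rangle^{1/2}|\tilde h|+\langle x\rangle^{3/2}|\partial\tilde h|$ is uniformly small. Then finite energy solutions with zero Cauchy data satisfy
$$\|v\|_{LE}\lesssim\|\tilde Pv\|_{L^1L^2+\ell_1^{1/2}}.\tag{5.2}$$
This is due to Metcalfe and Sogge [14]; in this form it is [12, Lemma 3.3].

The operator $\tilde P$ is symmetric, and (5.2) also holds backwards in time. Pairing $\tilde Pv$ with a backward solution gives the dual estimate
$$\|v\|_{L^\infty L^2}+\|v\|_{\ell_\infty^{-1/2}}\lesssim\|\tilde Pv\|_{L^1\dot H^{-1}+\ell_1^{3/2}}.\tag{5.3}$$

### 5.2. The endpoint estimate

Let $I_j=[2^j,2^{j+1})\cap[r_+,\infty)$, and define
$$\|v\|_{X_q}=\sup_{j\ge0}\Big(2^{-j}\int_0^T\!\!\int_{I_j}\|rv\|_{L^2(\mathbb S^2)}^q\,dr\,dt\Big)^{1/q},$$
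$$\|F\|_N=\Big\|2^{-j/p'}\int_0^T\!\!\int_{I_j}\|F\|_{L^2(\mathbb S^2)}\,r^2dr\,dt\Big\|_{\ell^p(j\ge0)},$$
with the usual meaning for $q=\infty$. Clearly $\|v\|_{X_2}\le\|v\|_{\ell_\infty^{-1/2}}$. Integrating $\partial_r|v|^2$ from infinity gives
$$\sup_r\,r^2\|v(r\,\cdot)\|_{L^2(\mathbb S^2)}^2\le2\|v\|_{L^2}\|\nabla v\|_{L^2}.\tag{5.4}$$

**Proposition 4.** *Let $2<p<\infty$. Let $\tilde Pv=F_1+F_2$ with zero Cauchy data, where $F_1\in L^1L^2$ is supported in $r\ge2$. Then*
$$\|v\|_{X_p}\lesssim\|F_1\|_N+\|F_2\|_{\ell_1^{1+1/p}}.$$

*Proof.* We treat the two sources separately.

*The source $F_2$.* Suppose that $F_2$ is supported in $\Gamma_j$ and has unit $L^2L^2$ norm. By (5.2)–(5.4), $\|v\|_{X_2}\lesssim2^{3j/2}$ and $\|v\|_{X_\infty}\lesssim2^j$. Hence
$$\|v\|_{X_p}\le\|v\|_{X_2}^{2/p}\|v\|_{X_\infty}^{1-2/p}\lesssim2^{j(1+1/p)}.$$
Summing over $j$ gives the claim for $F_2$.

*The source $F_1$.* Let $\alpha_j$ be the sequence whose $\ell^p$ norm is $\|F_1\|_N$. Let $\Pi_l$, $l\in\mathbb Z$, be the Littlewood–Paley projections in $x$. By (5.4) and Bernstein's inequality,
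$$\|(\Pi_lf)(r\,\cdot)\|_{L^2(\mathbb S^2)}\lesssim\min(r^{-1}2^{l/2},\,2^{3l/2})\,\|f\|_{L^2}.$$
By duality,
$$\beta_l:=2^{-l(1/2+1/p)}\|\Pi_lF_1\|_{L^1L^2}\lesssim\sum_j2^{-(l+j)/p}\min(1,2^{l+j})\,\alpha_j .$$
The kernel is summable in $l+j$, so $\|\beta\|_{\ell^p}\lesssim\|\alpha\|_{\ell^p}$.

Let $v_l$ solve $\tilde Pv_l=\Pi_lF_1$ with zero data. Then $v=\sum v_l$ in the energy space. By (5.3) and (5.2),
$$\|v_l\|_{X_2}+\|v_l\|_{L^\infty L^2}\lesssim2^{l(1/p-1/2)}\beta_l,\qquad\|\nabla v_l\|_{L^\infty L^2}\lesssim2^{l(1/p+1/2)}\beta_l .$$
By (5.4), also $\|v_l\|_{X_\infty}\lesssim2^{l/p}\beta_l$.

We sum these pieces by real interpolation (see [1]), and give the argument directly. Fix $j$ and use the measure $2^{-j}dr\,dt$ on $[0,T]\times I_j$. Put $y_l=\|rv_l\|_{L^2(\mathbb S^2)}$ and $y=\sum y_l$. Let $y^*$ be the decreasing rearrangement of $y$. For $i\in\mathbb Z$, Chebyshev's inequality gives
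$$y^*(2^{-i})\le2^{i/2}\sum_{l>i}\|y_l\|_{L^2}+\sum_{l\le i}\|y_l\|_{L^\infty}.$$
Therefore
$$2^{-i/p}y^*(2^{-i})\lesssim\sum_{l>i}2^{-(l-i)(1/2-1/p)}\beta_l+\sum_{l\le i}2^{-(i-l)/p}\beta_l .$$
Both kernels are summable because $2<p<\infty$. Hence
$$\|y\|_{L^p}^p\le\sum_i2^{-i}y^*(2^{-i})^p\lesssim\|\beta\|_{\ell^p}^p,$$
uniformly in $j$. ∎

### 5.3. Transfer to Kerr

Put $\|u\|_{\mathcal X}=\|Y^{\le2}u\|_{X_p}+\|\partial\nabla^{\le2}u\|_{L^\infty L^2}$.

**Proposition 5.** *Let $2<p<\infty$. Let $-\Box u=F$, where $F$ has bounded support and the data are supported in $r\le R$. Then*
$$\|u\|_{\mathcal X}\le C_R\big(B+\|Y^{\le2}F\|_N\big),\qquad B=\|(u,nu)(0)\|_{H^3\times H^2}+\|Y^{\le2}F\|_{L^1L^2}.$$

*Proof.* We may enlarge $R$. Write $\mathcal S^{-j}$ for the class of functions of $x$ with $\nabla^if=O(r^{-j-i})$ for all $i$.

For large $r$ we have $\sqrt{|g|}=\rho^2/r^2$. So $P=-(\rho^2/r^2)\Box$ has the form $\partial_t^2-\Delta_x-\partial_\alpha h^{\alpha\beta}\partial_\beta$, with $h\in\mathcal S^{-1}$. By (1.1), $P$ differs from a rotation-invariant operator by
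$$-\frac{a^2\sin^2\theta}{r^2}\partial_t^2+\frac{4a}{r\Delta}\partial_t\partial_\phi+\frac{a^2}{r^2\Delta}\partial_\phi^2\ \in\ \mathcal S^{-2}\partial^2+\mathcal S^{-3}\partial .$$
Thus $[P,Y]\in\mathcal S^{-2}\partial^2+\mathcal S^{-3}\partial$. Expressing $\partial_t^2$ through $P$ gives $[P,Y]\in\mathcal S^{-2}P+\mathcal S^{-2}\partial\nabla^{\le1}$. Consequently, for large $r$,
$$|PY^{\le2}v|\lesssim|Y^{\le2}Pv|+r^{-2}|\partial Y^{\le2}v|.\tag{5.5}$$

Cut off $h$ to a coefficient $\tilde h$ that equals $h$ for $r\ge R$ and vanishes for $r\le R/2$. The quantity required to be small in (5.2) is then $O(R^{-1/2})$.

Let $v=\zeta(r/R)u$, where $\zeta$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. The functions $Y^{\le2}v$ have zero Cauchy data. They have finite energy on $[0,T]$, since $u\in CH^3\cap C^1H^2$ has bounded support. By (5.5), we can write $\tilde PY^{\le2}v=F_1+F_2$ with
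$$|F_1|\lesssim\mathbf 1_{r\ge R}|Y^{\le2}F|,$$
$$|F_2|\le Cr^{-2}|\partial Y^{\le2}v|+C_R\mathbf 1_{R\le r\le2R}|\partial^{\le1}\nabla^{\le2}u|,$$
where $C$ is independent of $R$. By (5.2) and (5.1),
$$\|Y^{\le2}v\|_{LE}\le C_RB+CR^{-1}\|Y^{\le2}v\|_{LE}.$$
Fix $R$ so large that the last term is absorbed. Then $\|F_2\|_{L^2L^2(\Gamma_j)}\lesssim2^{-3j/2}B$. Since $1+1/p<3/2$, we get $\|F_2\|_{\ell_1^{1+1/p}}\lesssim B$. Proposition 4 now bounds the part $r\ge2R$ of $\|Y^{\le2}u\|_{X_p}$.

On $r\le2R$, consider $\|\nabla^{\le2}u\|_{L^2(\mathbb S^2)}$ as a function of $(t,r)$. By (5.1), its $L^2_{t,r}$ norm is $O(B)$. By (5.1), Hardy's inequality and the trace theorem, so is its $L^\infty_{t,r}$ norm. Hence its $L^p_{t,r}$ norm is $O(B)$. The remaining term of $\|u\|_{\mathcal X}$ is bounded by (5.1). ∎

### 5.4. Proof of Theorem (b)

Let $2<p\le p_c$ and $T\ge2$. Put $\Lambda(T)=T^\gamma$ if $\gamma>0$, and $\Lambda(T)=\log T$ if $\gamma=0$. We claim that if $u$ is supported in $r\lesssim T$, then $F=|u|^p$ satisfies
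$$\|Y^{\le2}F\|_{L^1L^2}\lesssim\|u\|_{\mathcal X}^p,\qquad\|Y^{\le2}F\|_N\lesssim\Lambda(T)^{1/p}\|u\|_{\mathcal X}^p .\tag{5.6}$$

Put $\nu(t,r)=\|Y^{\le2}u\|_{L^2(\mathbb S^2)}$. By definition,
$$\int_0^T\!\!\int_{I_j}\nu^p\,dr\,dt\lesssim2^{j(1-p)}\|u\|_{\mathcal X}^p .$$
By the chain rule,
$$|Y^{\le2}F|\lesssim|u|^{p-1}|Y^{\le2}u|+|u|^{p-2}|Yu|^2 .$$
We use the embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ in two ways.

First use them on $I\times\mathbb S^2$ with the product metric, where $I$ is a unit interval of radii. They give
$$\|Y^{\le2}F\|_{L^2(I\times\mathbb S^2,\,dr\,d\omega)}\lesssim\|\nu\|_{L^2(I)}^p\le\int_I\nu^p\,dr .$$
Summing over $I$ and integrating in time,
$$\|Y^{\le2}F\|_{L^1L^2}\lesssim\iint r\,\nu^p\,dr\,dt\lesssim\sum_j2^{j(2-p)}\|u\|_{\mathcal X}^p .$$
The sum converges because $p>2$. This is the first bound in (5.6).

Next use them on $\mathbb S^2$. They give $\|Y^{\le2}F\|_{L^2(\mathbb S^2)}\lesssim\nu^p$. The $j$-th term of the $N$ norm is therefore at most
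$$C\,2^{j(-1/p'+2+1-p)}\|u\|_{\mathcal X}^p=C\,2^{j\gamma/p}\|u\|_{\mathcal X}^p .$$
Only indices with $2^j\lesssim T$ contribute. Taking the $\ell^p$ norm gives the second bound in (5.6).

Now take data supported in $r\le R$, with $H^3\times H^2$ norm at most $\delta$. Let $u^{(0)}=0$, and let $u^{(i+1)}$ solve $-\Box u^{(i+1)}=|u^{(i)}|^p$ with these data. All iterates are supported in the causal future of the data, where $r\lesssim T$. Proposition 5 and (5.6) give
$$\|u^{(i+1)}\|_{\mathcal X}\le C\delta+C\Lambda(T)^{1/p}\|u^{(i)}\|_{\mathcal X}^p .$$
If $\Lambda(T)\delta^{p(p-1)}$ is small, then $\|u^{(i)}\|_{\mathcal X}\le2C\delta$ for all $i$. This condition holds for $T=\mathcal T(c,\delta)$ with $c$ small.

By Sobolev's inequality the iterates are uniformly bounded, so the nonlinearity is Lipschitz on their range. The energy inequality on $[0,T]$ then bounds $u^{(i+1)}-u^{(i)}$ in $CH^1\cap C^1L^2$ by $C_T^{\,i+1}/i!$. So the iterates converge to a solution on $[0,T]$, and this solution satisfies $\|u\|_{\mathcal X}\le2C\delta$. Taking $\delta\simeq\varepsilon$ gives $T_\varepsilon\ge\mathcal T(c,\varepsilon)$ for all data.

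Finally, suppose that the data are absorbed by time $t_1$. By (5.6), $\||u|^p\|_{L^1H^2}\lesssim\varepsilon^p$ on $[0,t_1]$. The energy inequality for $u-\varepsilon u_L$ shows that the data of $u$ on $\Sigma_{t_1}$ have $H^3\times H^2$ norm $O(\varepsilon^p)$. Restarting from $\Sigma_{t_1}$ with $\delta\simeq\varepsilon^p$ gives $T_\varepsilon\ge\mathcal T(c,\varepsilon^p)$. ∎

## References

1. J. Bergh, J. Löfström, *Interpolation Spaces*, Springer, 1976.
2. D. Catania, V. Georgiev, Blow-up for the semilinear wave equation in the Schwarzschild metric, *Differential Integral Equations* 19 (2006).
3. M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, Decay for solutions of the wave equation on Kerr exterior spacetimes III: the full subextremal case $|a|<M$, *Ann. of Math.* 183 (2016); arXiv:1402.7034.
4. W. Dai, D. Fang, C. Wang, Lifespan of solutions to the Strauss type wave system on asymptotically flat space-times, arXiv:2010.04309.
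5. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
6. M. Ikeda, M. Sobajima, K. Wakasa, Blow-up phenomena of semilinear wave equations and their weakly coupled systems, *J. Differential Equations* 267 (2019).
7. F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, *Manuscripta Math.* 28 (1979).
8. N.-A. Lai, M. Liu, K. Wakasa, C. Wang, Lifespan estimates for 2-dimensional semilinear wave equations in asymptotically Euclidean exterior domains, arXiv:2006.12192.
9. N.-A. Lai, Y. Zhou, Blow-up and lifespan estimate to a nonlinear wave equation in Schwarzschild spacetime, arXiv:2212.09046.
10. Y. Lin, N.-A. Lai, S. Ming, Lifespan estimate for semilinear wave equation in Schwarzschild spacetime, *Appl. Math. Lett.* 99 (2020).
11. H. Lindblad, Blow-up for solutions of $\Box u=|u|^p$ with small initial data, *Comm. PDE* 15 (1990).
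12. H. Lindblad, J. Metcalfe, C. D. Sogge, M. Tohaneanu, C. Wang, The Strauss conjecture on Kerr black hole backgrounds, *Math. Ann.* 359 (2014); arXiv:1304.4145.
13. M. Liu, C. Wang, Blow-up for semilinear wave equations on Kerr black hole backgrounds, arXiv:2212.14302.
14. J. Metcalfe, C. D. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, *SIAM J. Math. Anal.* 38 (2006).
15. J. Metcalfe, C. Wang, The Strauss conjecture on asymptotically flat space-times, *SIAM J. Math. Anal.* 49 (2017).
16. J. Schaeffer, The equation $\Box u=|u|^p$ for the critical value of $p$, *Proc. Roy. Soc. Edinburgh A* 101 (1985).
17. K. Wakasa, B. Yordanov, Blow-up of solutions to critical semilinear wave equations with variable coefficients, *J. Differential Equations* 266 (2019).
18. C. Wang, Long time existence for semilinear wave equations on asymptotically flat space-times, *Comm. PDE* 42 (2017); arXiv:1504.05652.
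19. B. Yordanov, Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions, *J. Funct. Anal.* 231 (2006).
20. Y. Zhou, Blow up of classical solutions to $\Box u=|u|^{1+\alpha}$ in three space dimensions, *J. Partial Differential Equations* 5 (1992).
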